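# Parameterized normalization and the Pila–Wilkie theorem for subanalytic sets in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Pila–Wilkie counting theorem for subanalytic sets over $\mathbb F_q((t))$, with no restriction on the characteristic. The bound is uniform in families and holds for algebraic points of bounded degree. We deduce the theorem for every rigid subanalytic set over a complete algebraically closed field of positive characteristic. A parameterized normalization lemma takes the place of smooth parameterization.

## 1. Introduction and Notation

In this paper we count algebraic points on subanalytic sets (Definition 1.1) over a local field of arbitrary positive characteristic. The main result (Theorem 6.3) concerns the points of such a set $X$ that have bounded degree and height at most $H$. All but $O(H^\epsilon)$ of them lie on algebraic arcs contained in $X$, uniformly as $X$ moves in a subanalytic family. This follows from a finer statement (Theorem 6.2), modelled on the blocks of Pila [17] and the semi-rational points of Habegger and Pila [14]. We also obtain the counting theorem for all rigid subanalytic sets in the sense of Lipshitz (Theorem 7.2).

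Pila and Wilkie [18] proved their theorem for o-minimal expansions of the real field. Cluckers, Comte and Loeser [9] proved it for $p$-adic subanalytic sets. Cluckers, Forey and Loeser [10] made that result uniform in the field, and so reached $\mathbb F_q((t))$ when the characteristic exceeds a bound depending on the defining formula. In arbitrary characteristic, after work of Demangos [11] on parameterizable sets, Binyamini and Kato [3] treated zero sets of analytic functions, including overconvergent families. Their theorem has been applied to Drinfeld modules by Binyamini, Novikov and Saettone [5]. The recent survey [8] describes this state of affairs. To our knowledge, the case of projections of analytic sets has remained open in every fixed positive characteristic.

There are two obstacles. The proofs in [9] and [10] use parameterizations built from cell decomposition, which is not available over $\mathbb F_q((t))$. Moreover, a projection may be inseparable, and then the image of the rational points bears little resemblance to the image over the algebraic closure (Remark 1.5).

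For the first obstacle we use the idea of Çelikler's Parameterized Normalization Lemma [7, Lemma 5.3]. Of the infinitely many coefficients of a power series with parameters, only finitely many compete for being the largest. After dividing by the largest and taking the quotients as new parameters, one can apply Weierstrass division without changing the original parameters. Repeating this normalizes all fibers of a family in finitely many ways. We prove the version that we need, working with rings of the kind used by van den Dries, Haskell and Macpherson [13]. For the second obstacle we also allow as parameters the components of an element with respect to a $p$-basis. Anscombe [1] used these components to study existentially definable sets in the language of rings.

Several other ideas are borrowed. Finite projections were substituted for parameterizations by Binyamini and Novikov [4] over the reals, and the approach of [3] is in the same spirit. Our auxiliary polynomials come from a Siegel lemma, as in Wilkie [19]. Our induction on an ambient algebraic set follows Bhardwaj and van den Dries [2]. The constants we obtain are not effective, and we make no claim about complements of subanalytic sets over $\mathbb F_q((t))$.

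The paper is arranged as follows. Section 2 collects elementary facts, and Section 3 introduces power series with parameters. Section 4 contains the normalization lemma. In Section 5 we show that a projection becomes piecewise smooth after a bijective, inseparable change of coordinates in the target. We count points in Section 6, and treat rigid subanalytic sets in Section 7.

Throughout, $q$ is a power of a prime $p$, and
$$F=\mathbb F_q(t),\qquad K=\mathbb F_q((t)),\qquad K^\circ=\mathbb F_q[[t]].$$
For a tuple of variables $z$, we write $K^\circ\langle z\rangle$ for the Noetherian ring of *restricted series*, that is, power series over $K^\circ$ whose coefficients tend to $0$. We use Weierstrass division in these rings [6, 5.2.1] and the analytic implicit function theorem freely. The fiber of a set $X$ over $y$ is denoted by $X_y$.

**Definition 1.1.** A subset of $(K^\circ)^n$ is *subanalytic* if it is a finite union of sets
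$$\{x:\ \phi(x,z)=0\text{ and }\psi(x,z)\ne0\text{ for some }z\in(K^\circ)^N\},$$
where $\phi,\psi\in K^\circ\langle x,z\rangle$.

**Definition 1.2.** An *algebraic arc* is a non-constant tuple $\gamma\in K[[s]]^n$ whose entries converge near $0$ and are algebraic over $K(s)$. The *algebraic part* $X^{\rm alg}$ of $X\subset K^n$ consists of the points $\gamma(0)$, where $\gamma$ is an algebraic arc with $\gamma(s)\in X$ for all small $s\in K$.

**Definition 1.3.** If $\alpha$ lies in a finite extension $L$ of $F$, its *height* is
$$h(\alpha)=\frac1{[L:F]}\sum_v\deg(v)\max(0,-\operatorname{ord}_v\alpha),$$
where $v$ runs over the places of $L$ and degrees are taken over $\mathbb F_q$. For $H\ge1$, we let $X(k,H)$ be the set of $x\in X$ such that $[F(x):F]\le k$ and $q^{h(x_i)}\le H$ for all $i$.

**Definition 1.4.** The maps $\lambda_0,\dots,\lambda_{p-1}:K\to K$ are defined by the unique expansion $a=\sum_{i<p}t^i\lambda_i(a)^p$. For $e\ge0$ put
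$$\mu_e:(K^\circ)^{p^e}\to K^\circ,\qquad \mu_e(\xi)=\sum_{i<p^e}t^i\xi_i^{p^e}.$$
This is a bijection, and the components of its inverse are the $e$-fold compositions of the $\lambda_i$. We also write $\mu_e$ for the induced bijection $(K^\circ)^{np^e}\to(K^\circ)^n$.

**Remark 1.5.**

i) The equation $a^2+tb^2=0$ forces $a=b=0$ in $K$, so finitely many equations can be merged into one. Thus the subanalytic sets are exactly the sets existentially definable in $K^\circ$ with the restricted series. Inequalities $|a|\le|b|$ may be used, since they say that $b$ divides $a$.

ii) Let $f$ be a restricted series in one variable and let $X=\{a^p+tf(a)^p:a\in K^\circ\}$. The $F$-points of $X$ correspond to the $F$-points on the graph of $f$. Over a complete algebraically closed field the same formula defines the whole unit disc, so no information about $X$ can be had there. The case $f=0$ shows that Definition 1.2 must allow inseparable arcs such as $s^p$.

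iii) The completion of any global function field $F'$ at a place has the form $\mathbb F_q((t))$ with $t\in F'$, and $F'$ then lies in a finite extension of $F$. So our results include rational points over all global function fields.

## 2. Preliminaries

In this section we record some facts about heights, polynomials and restricted series. The following properties come from the ultrametric inequality and the product formula.

* **(H1)** If $P\in\mathbb F_q[T_1,\dots,T_n]$ has degree at most $d_i$ in $T_i$, then $h(P(\alpha))\le\sum d_ih(\alpha_i)$. Also $h(t)=1$.
* **(H2)** We have $h(1/\alpha)=h(\alpha)$, and conjugates over $F$ have the same height.
* **(H3)** If $\alpha\in K^\times$ is algebraic over $F$, then $\operatorname{ord}_t\alpha\le[F(\alpha):F]\,h(\alpha)$.

**Lemma 2.1.** *For all $k$ and $e$ there is $b\ge1$ such that $\mu_e^{-1}$ maps $(K^\circ)^n(k,H)$ into $(K^\circ)^{np^e}(k,H^b)$ for every $H$.*

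*Proof.* Let $\alpha\in K$ have degree $j\le k$ over $F$, and put $L=F(\alpha)$. It suffices to show that $\lambda_i(\alpha)\in L$ and $h(\lambda_i(\alpha))=O(h(\alpha))$, with a constant depending only on $k$ and $p$.

Since $[L:L^p]=p$ and $t\notin K^p$, we have $L=L^p(t)=F(\alpha^p)$. Hence $\alpha=\sum_{l<j}c_l\alpha^{pl}$ with unique $c_l\in F$, and
$$\lambda_i(\alpha)=\sum_{l<j}\lambda_i(c_l)\alpha^l.$$
By Cramer's rule, the $c_l$ are rational functions over $\mathbb F_p$, of bounded degree, in the coefficients of the minimal polynomial of $\alpha$. So $h(c_l)=O(h(\alpha))$ by (H1) and (H2).

Any $c\in F$ is a quotient $f/g$ of polynomials in $t$ of degree at most $h(c)$. Then $\lambda_i(c)=\lambda_i(fg^{p-1})/g$ lies in $F$ and has height at most $h(c)$. Now apply (H1). ∎

**Definition 2.2.** A *cell* in $(K^\circ)^\nu$ of dimension $\delta$ and degree at most $B$ is a set
$$W=\{\xi:\ Q_1(\xi)=\dots=Q_{\nu-\delta}(\xi)=0,\ \det(\partial Q_i/\partial\xi_j)_{j\notin J}(\xi)\ne0\},$$
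where $J\subset\{1,\dots,\nu\}$ has $\delta$ elements and the $Q_i\in K^\circ[\xi]$ have degree at most $B$. We call $\xi_J=(\xi_j)_{j\in J}$ its *free coordinates*.

The free coordinates are local analytic coordinates on $W$. By Bézout's theorem, a cell of dimension $0$ has at most $B^\nu$ points.

**Lemma 2.3.** *Let $W$ be as above with $\delta\ge1$, and let $Q\in K^\circ[\xi_J]$ be nonzero of degree at most $B$. Then the zeros of $Q$ on $W$ are covered by at most $\deg Q$ cells of dimension $\delta-1$ and degree at most $B$.*

*Proof.* We use induction on $\deg Q$. A nonzero constant has no zeros.

Suppose that some $\partial Q/\partial\xi_j$ is a nonzero polynomial. The zeros of $Q$ on $W$ where this derivative does not vanish form a cell, with free coordinates indexed by $J\setminus\{j\}$. The other zeros are covered by applying the inductive hypothesis to $\partial Q/\partial\xi_j$.

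If all partial derivatives are zero, then $Q=\sum_{i<p}t^iQ_{(i)}^p$ with $Q_{(i)}\in K^\circ[\xi_J]$ of smaller degree. Every zero of $Q$ with coordinates in $K$ is a zero of all the $Q_{(i)}$. Apply the inductive hypothesis to a nonzero $Q_{(i)}$. ∎

The next lemma goes back to Denef and van den Dries [12]. It plays the role that strong Noetherianness plays in [7].

**Lemma 2.4.** *Let $G=\sum_\alpha G_\alpha(w)z^\alpha\in K^\circ\langle w,z\rangle$. There are a finite set $Z$ of multi-indices and $g_\alpha\in K^\circ\langle w,z\rangle$ such that*
$$G=\sum_{\alpha\in Z}G_\alpha(w)\,\bigl(z^\alpha+t\,g_\alpha(w,z)\bigr).$$

*Proof.* Let $I$ be the ideal of $K^\circ\langle w\rangle$ generated by all the $G_\beta$. Since $G_\beta\to0$, the Artin–Rees lemma gives integers $j_\beta\ge0$, tending to infinity, with $G_\beta\in t^{j_\beta}I$. Choose a finite $Z$ that contains every $\beta$ with $j_\beta=0$ and indexes a set of generators of $I$. For $\beta\notin Z$ write $G_\beta=t^{j_\beta}\sum_{\alpha\in Z}c_{\beta\alpha}G_\alpha$, and put $g_\alpha=\sum_{\beta\notin Z}t^{j_\beta-1}c_{\beta\alpha}z^\beta$. ∎

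## 3. Power Series with Parameters

In this section we set up rings in which a family of analytic sets can be handled as a single set.

Regard $K^\circ$ as a structure in the language with a function symbol for every restricted series, constants included. Fix a $(2^{\aleph_0})^+$-saturated elementary extension $\mathcal O$. It is a valuation ring with maximal ideal $t\mathcal O$ and residue field $\mathbb F_q$. The maps $\lambda_i$ and $\mu_e$ are definable, so they extend to $\mathcal O$ with the same first order properties.

We use compactness in the following form. If the set defined in $\mathcal O$ by a formula is covered by the sets defined by some family of formulas, then finitely many of them suffice, and the resulting inclusion also holds in $K^\circ$.

**Definition 3.1.** A *$D$-ring* is a subset $A\subset\mathcal O$ that is closed under all restricted series and contains every quotient $a/b\in\mathcal O$ with $a,b\in A$, $b\ne0$. Let $E$ be its field of fractions and let $z=(z_1,\dots,z_N)$. We define $A\{z\}\subset A[[z]]$ to be the ring of all series
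$$G(a,z)=\sum_\alpha G_\alpha(a)z^\alpha,$$
where $G\in K^\circ\langle w,z\rangle$, the tuple $w$ has any finite length, and $a$ is a tuple from $A$. We put $E\{z\}=E\otimes_AA\{z\}\subset E[[z]]$.

These rings are domains, and they are stable under the $\partial/\partial z_i$. Suppose that $G(a,z)=0$. By Lemma 2.4, we then have $G(a,b)=0$ for all $b\in\mathcal O^N$, and $G(a,z+b)=0$ for all $b\in A^N$. Apply this to the difference of two presentations of the same series. It follows that evaluation at $b\in\mathcal O^N$ is a well defined homomorphism $A\{z\}\to\mathcal O$, and that translation by $b\in A^N$ is a well defined automorphism. Both extend to $E\{z\}$, evaluation then taking values in the field of fractions of $\mathcal O$.

Let $f=G(a,z)$, and write $a=a_0+ta'$ with $a_0$ over $\mathbb F_q$ and $a'$ over $A$. Replacing $G$ by $G(a_0+tw,z)$ and $a$ by $a'$, we get a presentation in which $G$ modulo $t$ does not involve $w$. We call such a presentation *reduced*. For a reduced presentation, $G$ modulo $t$ equals the coefficientwise reduction $\bar f\in\mathbb F_q[z]$ of $f$. We say that $f$ is *regular in $z_N$* if $\bar f$ is monic as a polynomial in $z_N$.

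A *coordinate system* is a tuple $u=(u_1,\dots,u_N)$ of polynomials without constant terms that generate the ring $\mathbb F_p[z]$. For such a tuple we have $A\{u\}=A\{z\}$.

**Lemma 3.2.** *Let $N\ge1$ and $0\ne f\in E\{z\}$. There are $c\in E^\times$ and a coordinate system $u$ such that $cf$ lies in $A\{u\}$ and is regular in $u_N$. The ring $E\{z\}/(f)$ is then finite over $E\{u_1,\dots,u_{N-1}\}$.*

*Proof.* We may assume that $f=G(a,z)$. Take $Z$ as in Lemma 2.4. Since $\mathcal O$ is a valuation ring, some $G_{\alpha_0}(a)$ with $\alpha_0\in Z$ divides all $G_\alpha(a)$ with $\alpha\in Z$. It is nonzero because $f\neq0$. The quotients $c_\alpha$ lie in $A$, so
$$f/G_{\alpha_0}(a)=\sum_{\alpha\in Z}c_\alpha\bigl(z^\alpha+t\,g_\alpha(a,z)\bigr)$$
lies in $A\{z\}$. Its reduction is nonzero because $c_{\alpha_0}=1$. Up to a factor in $\mathbb F_q^\times$, this reduction is monic in $u_N$ for a suitable system $u_i=z_i-z_N^{e_i}$ $(i<N)$, $u_N=z_N$.

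Now take a reduced presentation $cf=G'(a',u)$. The restricted series $G'(w,u)$ is itself regular in $u_N$. We can therefore divide any restricted series by it, with a remainder that is a polynomial in $u_N$ of bounded degree. Substituting the parameters gives the last assertion. ∎

**Lemma 3.3.** *The ring $E\{z\}$ is Noetherian. For $b\in A^N$, the kernel $\mathfrak m_b$ of evaluation at $b$ is generated by the $z_i-b_i$, and the localization at $\mathfrak m_b$ is regular of dimension $N$. The class of $f\in\mathfrak m_b$ modulo $\mathfrak m_b^2$ is $\sum_i(\partial f/\partial z_i)(b)(z_i-b_i)$.*

*Proof.* For $N=0$ the ring is a field. By Lemma 3.2 and induction, its quotient by any nonzero element is Noetherian, so the ring is Noetherian.

For the rest we may translate $b$ to $0$. Setting $z_1=\dots=z_i=0$ maps $E\{z\}$ onto the domain $E\{z_{i+1},\dots,z_N\}$. The kernel is $(z_1,\dots,z_i)$, since $G-G|_{z_1=\dots=z_i=0}$ lies in the ideal $(z_1,\dots,z_i)$ of $K^\circ\langle w,z\rangle$. Thus $\mathfrak m_0$ has $N$ generators and height at least $N$. The last assertion follows by writing $f=\sum z_if_i$ and differentiating. ∎

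## 4. Normalization

In this section we normalize the fibers of a family uniformly. Two features matter for counting. The normalization is integral, so that no denominators appear. It also discards components of a fiber whose dimension is too large.

**Lemma 4.1.** *Let $\mathfrak p$ be a prime ideal of $E\{z\}$. There are a coordinate system $u$ and $d\le N$ such that*

i) *the map $E\{u_1,\dots,u_d\}\to E\{z\}/\mathfrak p$ is injective and finite;*

ii) *for $d<i\le N$, the ideal $\mathfrak p$ contains an element $\omega_i\in A\{u_1,\dots,u_i\}$ regular in $u_i$.*

*Proof.* If $\mathfrak p=0$, take $d=N$. Otherwise Lemma 3.2 gives $\omega_N$, and we apply induction to $\mathfrak p\cap E\{u_1,\dots,u_{N-1}\}$. A further change of $u_1,\dots,u_{N-1}$ leaves $\omega_N$ regular in $u_N$. ∎

**Definition 4.2.** A set $S\subset(K^\circ)^N$ is *of type $(d,r)$* if there are $u_1,\dots,u_d$ and $e_1,\dots,e_r$ in $K^\circ\langle z\rangle$ such that every element of $K^\circ\langle z\rangle$ agrees on $S$ with a sum
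$$\sum_{j=1}^rf_j(u_1,\dots,u_d)\,e_j,\qquad f_j\in K^\circ\langle T_1,\dots,T_d\rangle.$$

This property passes to subsets, and it persists when $d$ or $r$ is increased. Suppose that $u$ is a coordinate system and that, for $d<i\le N$, the series $\omega_i\in K^\circ\langle u_1,\dots,u_i\rangle$ is regular in $u_i$ of degree $r_i$. Dividing by $\omega_N,\dots,\omega_{d+1}$ in turn shows that their common zero set is of type $(d,\prod r_i)$.

**Lemma 4.3 (Uniform Normalization Lemma).** *Let $f_1,\dots,f_c,g\in K^\circ\langle y,z\rangle$, where $y$ has length $m$ and $z$ has length $N>c$. For $y\in(K^\circ)^m$ put*
$$M_y=\{b\in(K^\circ)^N:\ f(y,b)=0,\ \operatorname{rank}(\partial f/\partial z)(y,b)=c\}.$$
*Let $S_y$ be the set of $b\in M_y$ such that $g(y,\cdot)$ vanishes at $b$ but does not vanish identically on any neighborhood of $b$ in $M_y$. Then there is $r$ such that every $S_y$ is a union of at most $r$ sets of type $(N-c-1,r)$.*

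*Proof.* The families $M_y$ and $S_y$ are definable, so we may interpret them in $\mathcal O$. Fix $y\in\mathcal O^m$, take $A=\mathcal O$, and regard $f_i$ and $g$ as elements of $R=E\{z\}$. Apply Lemma 4.1 to each of the finitely many minimal primes $\mathfrak p$ of the ideal $(f,g)$, and call the resulting integer $d(\mathfrak p)$.

*Claim.* If $b\in S_y$ and $\mathfrak p\subset\mathfrak m_b$, then $d(\mathfrak p)\le N-c-1$.

By Lemma 3.3, the ring $R_{\mathfrak m_b}/(f)$ is regular of dimension $N-c$, and hence a domain. Suppose that $g$ is zero in it. Then $\theta g\in(f)$ for some $\theta\in\mathcal O\{z\}$ with $\theta(b)\ne0$. If $b'\equiv b$ modulo $t\theta(b)$, then $\theta(b')\equiv\theta(b)$ modulo $t\theta(b)$, so $\theta(b')\ne0$. Thus $g$ vanishes near $b$ in $M_y$, contrary to $b\in S_y$. Therefore
$$\dim R_{\mathfrak m_b}/(f,g)=N-c-1.$$

Now put $d=d(\mathfrak p)$ and consider the finite extension of domains $E\{u_1,\dots,u_d\}\subset R/\mathfrak p$. The ideal $\mathfrak m_b/\mathfrak p$ lies over the ideal of the point $(u_1(b),\dots,u_d(b))$. The local ring at that point is regular of dimension $d$, and hence normal. By the Going Down Theorem [16, Theorem 9.4], the ideal $\mathfrak m_b/\mathfrak p$ has height at least $d$. This proves the claim.

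For each $b\in S_y$, the ideal $\mathfrak m_b$ contains one of the minimal primes. So $S_y$ is covered by the zero sets of finitely many systems $(\omega_i)_{d<i\le N}$ as in Lemma 4.1, each with $d\le N-c-1$. Choose reduced presentations $\omega_i=G_i(a,u_1,\dots,u_i)$, using one tuple $a$ for all the systems. Then $y$ satisfies the formula

> there is a tuple $w$ such that $S_y$ is covered by the zero sets of the systems $(G_i(w,u))_i$.

By compactness, there are finitely many formulas of this kind such that every $y\in(K^\circ)^m$ satisfies one of them. As the presentations are reduced, $G_i(w,u)$ is regular in $u_i$, of a fixed degree, for every value of $w$ in $K^\circ$. The lemma now follows from the observation after Definition 4.2. ∎

## 5. Inseparability and Charts

In this section we deal with projections. Generic smoothness fails in characteristic $p$, but we shall see that it holds over a $D$-ring that is stable under the $\lambda_i$.

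For $G\in K^\circ\langle w,z\rangle$, the series $G(\mu_1(w'),z)$ involves the variables $w'$ only through their $p$-th powers. Expanding its coefficients as in Definition 1.4, we get
$$G(\mu_1(w'),z)=\sum_{i<p}\ \sum_{\alpha\in\{0,\dots,p-1\}^N}t^iz^\alpha\,G_{i\alpha}(w',z)^p\tag{$*$}$$
with restricted series $G_{i\alpha}$.

**Lemma 5.1.** *If a subset of $\mathcal O$ is stable under the $\lambda_i$, then so is the smallest $D$-ring $A$ containing it.*

*Proof.* Let $A'$ be the set of $a\in A$ with all $\lambda_i(a)\in A$. It contains the given subset. By $(*)$ with $N=0$, it is closed under restricted series. If $a,b\in A'$ and $a/b\in\mathcal O$, then $\lambda_i(a/b)=\lambda_i(ab^{p-1})/b$. This is a quotient of elements of $A$ that lies in $\mathcal O$, so it lies in $A$. Hence $A'$ is a $D$-ring, and $A'=A$. ∎

**Lemma 5.2.** *Let $A$ be a $D$-ring stable under the $\lambda_i$. Let $b\in\mathcal O^N$, and let $\phi\in A\{z\}$ vanish at $b$. Then there are $c\ge0$ and $P_1,\dots,P_c,U_1,\dots,U_c,\theta\in A\{z\}$ such that*
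$$\theta\phi=\sum_iU_iP_i,\qquad P(b)=0,\qquad\theta(b)\ne0,\qquad\operatorname{rank}(\partial P/\partial z)(b)=c.$$

*Proof.* Put $R=E\{z\}$. By $(*)$ and the identity $1/a=a^{p-1}(1/a)^p$, the ring $R$ is generated by $R^p$, $t$ and $z$. Hence $\Omega_{R/F}$ is generated by the $dz_j$. The derivations $\partial/\partial z_j$ show that these form a basis and that $df=\sum_j(\partial f/\partial z_j)\,dz_j$.

Let $\mathfrak p\subset R$ be the kernel of evaluation at $b$, and let $L$ be the residue field of $R_{\mathfrak p}$. It embeds in the field of fractions of $\mathcal O$, where $t$ is not a $p$-th power. Thus $L\otimes_FF^{1/p}=L[T]/(T^p-t)$ is a field, and $L$ is separable over $F$. By [16, Theorems 26.9 and 25.2], the map
$$\mathfrak pR_{\mathfrak p}/\mathfrak p^2R_{\mathfrak p}\longrightarrow\Omega_{R/F}\otimes_RL$$
is injective.

Since $R$ is Noetherian, we can choose $P_1,\dots,P_c\in\mathfrak p\cap A\{z\}$ giving a basis of the space on the left. By injectivity, their Jacobian matrix has rank $c$ at $b$. By Nakayama's lemma they generate $\mathfrak pR_{\mathfrak p}$. Express $\phi$ in terms of them and clear denominators. ∎

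**Definition 5.3.** Let $Y\subset(K^\circ)^n\times(K^\circ)^N$. A *chart* of $Y$ consists of an integer $e\ge0$ and series
$$f_1,\dots,f_s,g\in K^\circ\langle\xi,v\rangle,\qquad P_1,\dots,P_c,\theta\in K^\circ\langle\xi,v,z\rangle,$$
where $\xi$ has length $np^e$ and $v$ has length $s$, subject to the following condition. Put
$$V=\{(\xi,v):\ f=0,\ \det(\partial f/\partial v)\ne0,\ g=0\},$$
$$\widetilde V=\{(\xi,v,z):\ (\xi,v)\in V,\ P=0,\ \theta\ne0,\ \operatorname{rank}(\partial P/\partial z)=c\}.$$
Then the map $(\xi,v,z)\mapsto(\mu_e(\xi),z)$ must send $\widetilde V$ into $Y$. Its image is the *image of the chart*.

So $V$ is locally an analytic subset of the $\xi$-space, and $\widetilde V\to V$ has an analytic section through each of its points.

**Theorem 5.4.** *The zero set $Y$ of any $\phi\in K^\circ\langle x,z\rangle$ is the union of the images of finitely many charts.*

*Proof.* By compactness, it suffices to show that every zero $(a,b)$ of $\phi$ in $\mathcal O$ belongs to the image, interpreted in $\mathcal O$, of some chart.

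Let $A$ be the smallest $D$-ring containing the coordinates of $\mu_e^{-1}(a)$ for all $e$. It is stable under the $\lambda_i$ by Lemma 5.1. Apply Lemma 5.2 to $\phi(a,z)$ and $b$, and fix presentations of $P_i$, $U_i$ and $\theta$.

These presentations use finitely many elements of $A$, each obtained from the generators in finitely many steps. The coordinates of $\mu_e^{-1}(a)$ are polynomials over $K^\circ$ in those of $\mu_{e+1}^{-1}(a)$. Hence, for some $e$ and $\xi^0=\mu_e^{-1}(a)$, all these elements occur in a sequence $v^0=(v^0_1,\dots,v^0_s)$ with
$$v^0_j=\frac{\alpha_j(\xi^0,v^0_1,\dots,v^0_{j-1})}{\beta_j(\xi^0,v^0_1,\dots,v^0_{j-1})},$$
where $\alpha_j,\beta_j$ are restricted series and the denominators are nonzero. Put $f_j=\beta_jv_j-\alpha_j$. The matrix $\partial f/\partial v$ is triangular, and its determinant $\prod\beta_j$ is nonzero at $(\xi^0,v^0)$.

We may now regard $P_i$, $U_i$ and $\theta$ as restricted series in $(\xi,v,z)$, to be specialized at $(\xi^0,v^0)$. Write
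$$G=\theta\cdot\phi(\mu_e(\xi),z)-\sum_iU_iP_i=\sum_\alpha G_\alpha(\xi,v)z^\alpha.$$
Every $G_\alpha$ vanishes at $(\xi^0,v^0)$. Take $Z$ as in Lemma 2.4, and merge the equations $G_\alpha=0$, $\alpha\in Z$, into one equation $g=0$ by Remark 1.5(i).

On the resulting set $\widetilde V$ we have $G=0$, $P=0$ and $\theta\ne0$, so $\phi(\mu_e(\xi),z)=0$. We have therefore defined a chart. In $\mathcal O$, the set $\widetilde V$ contains $(\xi^0,v^0,b)$, which maps to $(a,b)$. ∎

## 6. Counting Algebraic Points

In this section we prove the main results. We first show that a normalization suffices for the construction of auxiliary polynomials.

**Lemma 6.1.** *For all $d,r,k$ and $\epsilon>0$ there is $B$ with the following property. Let $S\subset(K^\circ)^N$ be of type $(d,r)$, let $\pi$ be the projection onto some $d+1$ of the coordinates, and let $H\ge1$. Then $\pi(S)(k,H)$ is covered by the zero sets of at most $q^dH^\epsilon$ nonzero polynomials over $\mathbb F_q[t]$ of degree at most $B$.*

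*Proof.* Choose a positive integer $\kappa$ with $d/\kappa\le\epsilon$, and put
$$\Delta=r\,(k(d+3))^{d+1}\kappa^d+1,\qquad\tau=k(d+3)\kappa\Delta.$$
Let $\ell$ be the least positive integer with $q^{\kappa\ell}\ge H$. Take $u$ and $e_j$ as in Definition 4.2, and divide $S$ into classes according to the value of $u$ modulo $t^\ell$. There are at most $q^{\ell d}\le q^dH^\epsilon$ classes. We find one polynomial for each class $S'$.

Let $u^0$ be the value of $u$ at a point of $S'$, and let $x$ denote the $d+1$ chosen coordinates. For each $\alpha\in\{0,\dots,\Delta-1\}^{d+1}$ we have an expansion on $S$ of the form
$$x^\alpha=\sum_{j=1}^r\sum_{\beta\in\mathbb N^d}c_{\alpha j\beta}\,(u-u^0)^\beta e_j,\qquad c_{\alpha j\beta}\in K^\circ.$$
We look for $Q=\sum_\alpha a_\alpha x^\alpha$, with $a_\alpha\in\mathbb F_q[t]$ of degree less than $\Delta\kappa\ell$, such that
$$\sum_\alpha a_\alpha c_{\alpha j\beta}\equiv0\pmod{t^{\ell\tau}}\qquad\text{for all }j\le r\text{ and }|\beta|<\tau.$$
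These are at most $r\ell\tau^{d+1}$ homogeneous linear equations over $\mathbb F_q$, in $\kappa\ell\Delta^{d+2}$ unknowns. By the choice of $\Delta$ there are more unknowns than equations, so a nonzero $Q$ exists. On $S'$ the terms with $|\beta|\ge\tau$ are divisible by $t^{\ell\tau}$ as well. Hence $\operatorname{ord}_tQ(x)\ge\ell\tau$ for all $x\in\pi(S')$.

Now let $x\in\pi(S')(k,H)$. Its coordinates have height at most $\kappa\ell$, so $h(Q(x))\le(d+2)\Delta\kappa\ell$ by (H1). If $Q(x)$ were nonzero, (H3) would give
$$\operatorname{ord}_tQ(x)\le k(d+2)\Delta\kappa\ell<\ell\tau.$$
Thus $Q(x)=0$, and we may take $B=(d+1)\Delta$. ∎

In the next theorem no arithmetic condition is placed on $y$ or $z$.

**Theorem 6.2.** *Let $X\subset(K^\circ)^m\times(K^\circ)^n\times(K^\circ)^l$ be subanalytic, let $k\ge1$ and let $\epsilon>0$. There are $B$ and $C$ such that, for every $y\in(K^\circ)^m$ and $H\ge1$, there is a set $\mathcal W$ of at most $CH^\epsilon$ pairs $(e,W)$ with the following properties.*

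i) *In each pair, $e\le B$ and $W\subset(K^\circ)^{np^e}$ is a cell of degree at most $B$.*

ii) *Let $(x,z)\in X_y$ with $x\in(K^\circ)^n(k,H)$. Then there are $(e,W)\in\mathcal W$ and a map $\zeta$, analytic near $\xi=\mu_e^{-1}(x)$, such that $\xi\in W$, $\zeta(\xi)=z$, and*
$$(\mu_e(\xi'),\zeta(\xi'))\in X_y\qquad\text{for all }\xi'\in W\text{ close to }\xi.$$

*Proof.* We may treat the members of a finite union separately, and we may absorb the quantified variables into $z$. A condition $\psi\ne0$ is open, so it does not affect (ii). Hence we may assume that $X$ is the zero set of one series $\phi(y,x,z)$.

Apply Theorem 5.4 with $(y,x)$ in place of $x$. It suffices to treat the points in the image of one chart. Write the variables of this chart as $(\eta,\xi,v,z)$, where $y=\mu_e(\eta)$ and $x=\mu_e(\xi)$, and put $\nu=np^e$. Note that $y$ determines $\eta$.

For a cell $W\subset(K^\circ)^\nu$ put
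$$M_\eta(W)=\{(\xi,v):\ \xi\in W,\ f(\eta,\xi,v)=0,\ \det(\partial f/\partial v)(\eta,\xi,v)\ne0\}.$$
This is a manifold of the same dimension as $W$. We say that $W$ *captures* a point $(\xi,v)\in V_\eta$ if $\xi\in W$ and $g(\eta,\cdot)$ vanishes on a neighborhood of $(\xi,v)$ in $M_\eta(W)$.

*Claim.* For all $\delta$, $B_0$ and $\epsilon'>0$ there are $B_1$ and $C_1$ such that the following holds. For every $\eta$, every $H\ge1$, and every cell $W$ of dimension $\delta$ and degree at most $B_0$, there are at most $C_1H^{\epsilon'}$ cells of degree at most $B_1$ that together capture all $(\xi,v)\in V_\eta$ with $\xi\in W(k,H)$.

We use induction on $\delta$. If $\delta=0$, then $M_\eta(W)$ is discrete, and $W$ itself captures all these points.

Let $\delta\ge1$, and let $W$ have equations $Q_1,\dots,Q_{\nu-\delta}$ and free coordinates $\xi_J$. Apply Lemma 4.3 to the system $(Q,f)$ and the series $g$, in the variables $(\xi,v)$. The parameters are $\eta$ and the coefficients of the $Q_i$, so a single family covers all cells of dimension $\delta$ and degree at most $B_0$.

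On $M_\eta(W)$, the Jacobian matrix of $(Q,f)$ with respect to $v$ and the non-free coordinates is block triangular and invertible. So $M_\eta(W)$ is an open subset of the manifold in Lemma 4.3. It follows that the points of $V_\eta$ over $W$ that are not captured by $W$ lie in at most $r$ sets of type $(\delta-1,r)$, with $r$ independent of $\eta$ and $W$.

Consider those among them with $\xi\in W(k,H)$. By Lemma 6.1, the tuples $\xi_J$ lie on the zero sets of $O(H^{\epsilon'/2})$ nonzero polynomials of bounded degree. By Lemma 2.3, the points $\xi$ then lie in $O(H^{\epsilon'/2})$ cells of dimension $\delta-1$ and bounded degree. Apply the inductive hypothesis with $\epsilon'/2$ to each of these cells, and add $W$ to the resulting list. This proves the claim.

Take $b$ from Lemma 2.1. Apply the claim to the cell $(K^\circ)^\nu$, with $H^b$ in place of $H$ and $\epsilon'=\epsilon/b$. This gives $O(H^\epsilon)$ cells of bounded degree.

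Let $(x,z)$ be as in (ii), and suppose that $(y,x,z)$ is the image of $(\eta,\xi,v,z)\in\widetilde V$. Then one of these cells, say $W$, captures $(\xi,v)$. By the implicit function theorem, the equations $f=0$ and then $P=0$ have analytic solutions $v(\xi')$ and $\zeta(\xi')$ near $\xi$, taking the values $v$ and $z$ at $\xi$. For $\xi'\in W$ close to $\xi$ we have $g(\eta,\xi',v(\xi'))=0$. The remaining conditions defining $\widetilde V$ are open. Hence $(\eta,\xi',v(\xi'),\zeta(\xi'))\in\widetilde V$, which gives (ii). ∎

**Theorem 6.3.** *Let $X\subset(K^\circ)^m\times(K^\circ)^n$ be subanalytic, let $k\ge1$ and let $\epsilon>0$. There is $C$ such that*
$$\#\bigl(X_y\setminus X_y^{\rm alg}\bigr)(k,H)\le CH^\epsilon$$
*for all $y\in(K^\circ)^m$ and all $H\ge1$.*

*Proof.* Apply Theorem 6.2 with $l=0$. The cells of dimension $0$ account for $O(H^\epsilon)$ points in all.

For any other $x\in X_y(k,H)$, property (ii) holds with a cell $W$ of positive dimension. Add $s$ to one free coordinate of $\xi=\mu_e^{-1}(x)$, keep the other free coordinates fixed, and solve the equations of $W$ for the rest. This gives a non-constant convergent $\gamma(s)$ in $W$ with $\gamma(0)=\xi$. Its non-free entries are a nonsingular solution of a square polynomial system over $K(s)$, so they are algebraic over $K(s)$.

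The tuple $\mu_e\circ\gamma$ is also convergent and algebraic. It is non-constant because $\mu_e$ is injective on points over $K^\circ$. It passes through $x$ and lies in $X_y$ for small $s$. Hence $x\in X_y^{\rm alg}$. ∎

## 7. Rigid Subanalytic Sets

In this section $\bar K$ is any complete algebraically closed extension of $K$, with closed unit disc $\bar K^\circ$ and open unit disc $\bar K^{\circ\circ}$. For subsets of $\bar K^n$, we read Definition 1.2 with $\bar K$ in place of $K$. Once $k\ge p$, the algebraic points of degree at most $k$ lie in no single finite extension of $K$, so Theorem 6.3 does not apply to them directly.

A subset of $(\bar K^\circ)^n$ is *rigid subanalytic* if it is first order definable in Lipshitz's language of separated power series over $\bar K$. By his quantifier elimination theorem [15, Theorem 3.8.1], in the form described in [7, Section 1], such a set is a finite union of *basic* sets. A basic set consists of the $x$ for which the successive quotients
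$$v_j=\frac{\alpha_j(x,v_1,\dots,v_{j-1})}{\beta_j(x,v_1,\dots,v_{j-1})},\qquad j=1,\dots,s,$$
have nonzero denominators, lie in prescribed discs $\bar K^\circ$ or $\bar K^{\circ\circ}$, and satisfy finitely many equations $g_i(x,v)=0$. Here $\alpha_j$, $\beta_j$ and $g_i$ are separated power series.

We need only one property of these series. Substitute elements of a Tate algebra $\bar K\langle w\rangle$ for the variables, of Gauss norm at most $1$ for those ranging over $\bar K^\circ$ and less than $1$ for those ranging over $\bar K^{\circ\circ}$. Then the result lies in $\bar K\langle w\rangle$. In particular, near each of its points a basic set is the zero set of finitely many convergent power series.

**Lemma 7.1.** *If $X\subset(\bar K^\circ)^n$ is rigid subanalytic, then $X\cap K^n$ is subanalytic.*

*Proof.* Call a set $Y=\{w\in(K^\circ)^N:\phi(w)=0\ne\psi(w)\}$, with $\phi,\psi$ restricted, a *piece*. To *refine* $Y$ means to write it as a finite union of images of pieces under maps given by restricted series, and to pull all functions back. A *Tate function* on $Y$ is the restriction of an element of $\bar K\langle w\rangle$.

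*Claim.* After refinement, a Tate function $f$ has the form $c\,f_0(1+f_1)$, where $c\in\bar K^\times$, $f_0\in K^\circ\langle w\rangle$, and $f_1\in\bar K\langle w\rangle$ has Gauss norm less than $1$.

The coefficients of $f$ lie in an infinite-dimensional closed $K$-subspace of $\bar K$ of countable type. There is a $K$-linear homeomorphism $\iota$ from the Tate algebra $K\langle z\rangle$ in one variable onto this subspace [6, 2.8.2]. After rescaling $\iota$, we have $f(w)=\iota(G(w,z))$ with $G\in K^\circ\langle w,z\rangle$.

Apply Lemma 2.4 to $G$. Where all $G_i$ with $i\in Z$ vanish, we have $f=0$. The rest of $Y$ is covered by the images of the pieces obtained by choosing $i_0\in Z$ and adding variables $w'_i$ with $G_i=w'_iG_{i_0}$, for $i\in Z\setminus\{i_0\}$. On such a piece, with $w'_{i_0}=1$, we have
$$f=G_{i_0}f',\qquad f'=\iota\Bigl(\sum_{i\in Z}w'_i(z^i+tg_i)\Bigr)\in\bar K\langle w,w'\rangle.$$
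At every point with coordinates in $K^\circ$ the argument of $\iota$ is nonzero modulo $t$, so $f'$ does not vanish there. As $K^\circ$ is compact, $|f'|$ has a positive lower bound on these points. For large $j$, each substitution $(w,w')\mapsto b+t^j(w,w')$, with $b$ over $K^\circ$, therefore turns $f'$ into $f'(b)(1+f_1)$ with $f_1$ as required. Finitely many $b$ suffice, and the claim follows.

We may assume that $X$ is basic. We show by induction on $j$ that the $x\in(K^\circ)^n$ for which $v_1,\dots,v_j$ exist and lie in their discs form a finite union of images of pieces, on each of which $v_1,\dots,v_j$ are Tate functions.

Assume this for $j-1$. Refining by small balls centered at points of the piece, we may suppose that the series representing $v_1,\dots,v_{j-1}$ have Gauss norm at most $1$ or less than $1$, as their discs require. Then $\alpha_j$ and $\beta_j$ are Tate functions. By the claim we may write $\alpha_j=c\,\alpha(1+f_1)$ and $\beta_j=c'\beta(1+f_2)$, with $\alpha,\beta$ restricted.

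Since $K$ is discretely valued, there is an integer $a$ such that the conditions on $v_j$ say precisely that $\beta\ne0$ and $\alpha=t^aw''\beta$ for some $w''\in K^\circ$. This defines a new piece. On it $v_j=(c/c')t^aw''(1+f_1)/(1+f_2)$ is a Tate function, which completes the induction.

In the same way the $g_i$ become Tate functions, and the claim turns the equations $g_i=0$ into equations between restricted series. ∎

**Theorem 7.2.** *Let $X\subset(\bar K^\circ)^m\times(\bar K^\circ)^n$ be rigid subanalytic, let $k\ge1$ and let $\epsilon>0$. There is $C$ such that*
$$\#\bigl(X_y\setminus X_y^{\rm alg}\bigr)(k,H)\le CH^\epsilon$$
*for all $y\in(K^\circ)^m$ and $H\ge1$. In particular, taking $m=0$, the bound holds for every rigid subanalytic set.*

*Proof.* We may assume that $X$ is basic. Near each of its points, $X_y$ then agrees with its topological closure $\overline{X_y}$.

For $j\le k$, let $\sigma_j$ send a list $(x^{(1)},\dots,x^{(j)})$ of points of $\bar K^n$ to the coefficients of the form
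$$\prod_{a=1}^j\bigl(T_0+x^{(a)}_1T_1+\dots+x^{(a)}_nT_n\bigr).$$
This is a finite morphism, and it determines the list up to order. For $i\le j$, let $\Sigma^{ij}$ be the set of pairs $(y,\sigma_j(w))$ with coordinates in $K$, where $w$ is a list of $j$ points of $(\bar K^\circ)^n$ having at least $i$ entries in $\overline{X_y}$. By Lemma 7.1, the set $\Sigma^{ij}$ is subanalytic.

Let $x\in X_y(k,H)$ and put $j=[K(x):K]$. Let $w_0$ list the conjugates of $x$ over $K$, each repeated as often as the inseparable degree. Let $i$ be the number of its entries in $\overline{X_y}$. The point $c=\sigma_j(w_0)$ gives the coefficients of a norm form, so its coordinates lie in $K^\circ$. By (H1) and (H2),
$$c\in\Sigma^{ij}_y(k^k,H^{kn}).$$
At most $k$ points $x$ give the same $c$. By Theorem 6.3, for all but $O(H^\epsilon)$ of the points $x$ there is an algebraic arc $\gamma$ in $\Sigma^{ij}_y$ with $\gamma(0)=c$. We show that then $x\in X_y^{\rm alg}$.

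Choose $s_l\to0$ in $K$ such that the $\gamma(s_l)$ are distinct and different from $c$. Write $\gamma(s_l)=\sigma_j(w_l)$, where $w_l$ has at least $i$ entries in $\overline{X_y}$. The arc $\gamma$ lies on an algebraic curve $\Gamma$. Let $\widetilde\Gamma$ be the normalization, over $\bar K$, of the union of the one-dimensional components of $\sigma_j^{-1}(\Gamma)$.

All but finitely many $w_l$ lift to $\widetilde\Gamma$. Since $\widetilde\Gamma\to\Gamma$ is finite, continuity of roots shows that a subsequence of the lifts converges. The curve $\widetilde\Gamma$ is smooth, so a local parameter at the limit gives an algebraic arc $\beta=(\beta^{(1)},\dots,\beta^{(j)})$ over $\bar K$. The list $\beta(0)$ is a permutation of $w_0$. Along the subsequence we have $w_l=\beta(s'_l)$, with $0\ne s'_l\to0$.

If $\beta^{(a)}(0)\notin\overline{X_y}$, then $\beta^{(a)}(s'_l)\notin\overline{X_y}$ for large $l$. Exactly $i$ indices remain, so for large $l$ all the corresponding entries of $w_l$ lie in $\overline{X_y}$. In particular, if $\beta^{(a)}(0)=x$, then $\beta^{(a)}(s'_l)\in X_y$ for large $l$. The local equations of $X_y$ at $x$, composed with $\beta^{(a)}$, thus have zeros accumulating at $0$ and vanish identically. So every entry $\beta^{(a)}$ through $x$ lies in $X_y$ for small values of the parameter.

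Finally, suppose that all the entries through $x$ are constant. Then the form with coefficients $\gamma(s_l)$ contains the linear factor belonging to $x$ at least as often as the form with coefficients $c$ does. Since $\gamma(s_l)$ is defined over $K$, the same holds for every conjugate of $x$. This forces $\gamma(s_l)=c$, a contradiction. Hence some entry through $x$ is non-constant, and $x\in X_y^{\rm alg}$. ∎

## References

[1] S. Anscombe, *Existentially generated subfields of large fields*, J. Algebra 517 (2019).

[2] N. Bhardwaj and L. van den Dries, *On the Pila–Wilkie theorem*, Expo. Math. 40 (2022).

[3] G. Binyamini and F. Kato, *Rational points of rigid-analytic sets: a Pila–Wilkie type theorem*, Algebra Number Theory 19 (2025).

[4] G. Binyamini and D. Novikov, *The Pila–Wilkie theorem for subanalytic families: a complex analytic approach*, Compos. Math. 153 (2017).

[5] G. Binyamini, D. Novikov and F. M. Saettone, *The Pila–Zannier strategy for Drinfeld modules and Drinfeld modular curves*, arXiv:2607.19952.

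[6] S. Bosch, U. Güntzer and R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[7] Y. F. Çelikler, *Dimension theory and parameterized normalization for $D$-semianalytic sets over non-Archimedean fields*, J. Symbolic Logic 70 (2005).

[8] R. Cluckers, *From cell decomposition to motivic integration, Hensel minimality, and point counting*, arXiv:2610.09852.

[9] R. Cluckers, G. Comte and F. Loeser, *Non-Archimedean Yomdin–Gromov parametrizations and points of bounded height*, Forum Math. Pi 3 (2015).

[10] R. Cluckers, A. Forey and F. Loeser, *Uniform Yomdin–Gromov parametrizations and points of bounded height in valued fields*, Algebra Number Theory 14 (2020).

[11] L. Demangos, *$T$-modules and Pila–Wilkie estimates*, J. Number Theory 154 (2015).

[12] J. Denef and L. van den Dries, *$p$-adic and real subanalytic sets*, Ann. of Math. 128 (1988).

[13] L. van den Dries, D. Haskell and D. Macpherson, *One-dimensional $p$-adic subanalytic sets*, J. London Math. Soc. 59 (1999).

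[14] P. Habegger and J. Pila, *O-minimality and certain atypical intersections*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[15] L. Lipshitz, *Rigid subanalytic sets*, Amer. J. Math. 115 (1993).

[16] H. Matsumura, *Commutative ring theory*, Cambridge University Press, 1986.

[17] J. Pila, *On the algebraic points of a definable set*, Selecta Math. 15 (2009).

[18] J. Pila and A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. 133 (2006).

[19] A. J. Wilkie, *Rational points on definable sets*, in *O-minimality and Diophantine geometry*, London Math. Soc. Lecture Note Ser. 421, 2015.
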